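\documentclass[11pt]{amsart}

\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nevbir}{Nev_{\operatorname{bir}}}

\begin{document}

\title{A Siegel theorem in arbitrary dimension and its consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

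\begin{abstract}
Let $D$ be a simple normal crossings divisor on a smooth projective variety $X$
of dimension $n$. We prove that if $X\setminus D$ has a Zariski-dense set of
integral points, or a Zariski-dense entire curve, then one can choose at most
$8n\log(3n)$ components of $D$ so that every nonconstant regular function on
$X\setminus D$ has a pole along one of them. No positivity is assumed, and the
bound is optimal up to a factor $O(\log n)$. Consequently, if Runge's geometric
condition holds for $8n\log(3n)$ places, then $S$-integral points are degenerate
over every number field and for every $S$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $k$ be a number field, and let $S$ be a finite set of its places that
includes the archimedean ones. Varieties are geometrically integral. A set of
rational points on a quasi-projective variety $U$ is \textbf{$S$-integral} if it
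consists of $\mathscr O_{k,S}$-points of one quasi-projective model of $U$. We
call $U$ \textbf{degenerate} if no $S'$-integral subset of $U(k')$ is Zariski
dense, whatever the finite extension $k'/k$ and the finite set $S'$. A complex
variety is called \textbf{degenerate} if no holomorphic map from $\CC$ to it has
Zariski-dense image.

The model for all degeneracy theorems is that of Siegel, whose complex
counterpart is Picard's theorem.

\begin{tha}
A curve with more than two points at infinity is degenerate.
\end{tha}

In higher dimension one cannot simply count the divisors at infinity, since
blowing up creates as many as one likes. Extensions of Theorem A therefore
either compare this number with the Picard number, as in Vojta
\cite{vojta_ssav}, or count only divisors with some positivity. The following
results of Levin \cite{levin_annals,levin_runge} are typical.

\begin{thb}
Let $D_1,\dots,D_q$ be effective divisors on a smooth projective variety $X$ of
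dimension $n$, all defined over $k$, such that no point lies on more than $m$ of
them. Let $U$ be the complement of their union.
\begin{enumerate}
\item[(a)] If all $D_j$ are big and $q>2mn$, then $U$ is degenerate.
\item[(b)] If all $D_j$ have positive Iitaka dimension and $q>m|S|$, then no
$S$-integral subset of $U(k)$ is Zariski dense.
\end{enumerate}
\end{thb}

Part (a) rests on Schmidt's Subspace Theorem, applied as by Corvaja and Zannier
\cite{cz_curves,cz_surfaces}. Better bounds under further hypotheses are given in
\cite{ef,autissier,HL}. Ru and Vojta \cite{RV1,RV2} condensed the method into one
condition: a Nevanlinna constant of the boundary should be less than $1$. This
condition has then to be verified by a separate computation for each class of
varieties.

Part (b) is Runge's method. All that it requires is that, given any $|S|$ points
at infinity, some nonconstant regular function on $U$ should remain regular at
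those points. This condition is qualitative, but it depends on $S$.

The aim of this paper is to show that a condition of Runge's type, with a number
depending only on the dimension, always suffices for the Subspace Theorem to
succeed. We count the divisors at infinity in the following way.

\begin{definition}\label{def_pol}
Let $X$ be a smooth projective variety and $D$ a simple normal crossings divisor
on $X$. The \textbf{polar number} $\pol(X,D)$ is the smallest size of a set $T$
of irreducible components of $D$ such that every nonconstant regular function on
$X\setminus D$ has a pole along some member of $T$. Components and functions are
taken over an algebraic closure of the ground field.
\end{definition}

For a curve, $\pol(X,D)$ is the number of points at infinity, by Riemann--Roch.
In general it cannot increase when one blows up in the boundary. Put
$$s(n)=\lfloor 8n\log(3n)\rfloor\;.$$

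\begin{thm}
Let $X$ be a smooth projective variety of dimension $n\ge1$ over a number field
or over $\CC$, and let $D$ be a simple normal crossings divisor on $X$. If
$$\pol(X,D)>s(n)\;,$$
then $X\setminus D$ is degenerate.
\end{thm}

Thus a nondegenerate $X\setminus D$ is obtained by deleting at most $s(n)$ prime
divisors from a variety whose regular functions are all constant. The components
of $D$ may all be rigid, $X\setminus D$ need not be affine, and the Picard number
plays no role.

The torus $\mathbb G_{\mathrm m}^n\subseteq(\PP^1)^n$ is not degenerate and has
polar number $2n$. So $s(n)$ is optimal to within a factor $4\log(3n)$. We have
not been able to decide whether the theorem holds with $2n$, as it does for
curves.

The link with Runge's method is expressed by the next corollary, which needs no
smoothness or normal crossings hypothesis.

\begin{corollary}\label{cor_runge}
Let $U$ be a nonempty open subset of a projective variety $X$ of dimension
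$n\ge1$. Suppose that for every set of at most $s(n)$ geometric points of $X$
there is a nonconstant rational function, over the algebraic closure, that is
regular on $U$ and at those points. Then $U$ is degenerate.
\end{corollary}

When there are more functions, the exceptional set becomes uniform.

\begin{theorem}\label{thm_big}
Let $X$ and $D$ be as in the Main Theorem, over a number field $k$. Suppose that
$D$ remains big whenever at most $s(n)$ of its geometric components are deleted.
Then there is a proper closed subset $Z$ of $X$ such that, for all $k'$ and $S'$,
every $S'$-integral subset of $(X\setminus D)(k')$ has only finitely many points
outside $Z$.
\end{theorem}

These hypotheses are of a different kind from those of Theorem B(a). They supply
one function for each small set of components, with no control on the orders of
its poles, and a given point may lie on the polar divisors of almost all of these
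functions. So there is no evident line sheaf to which the Subspace Theorem should
be applied.

We argue by duality instead. If no space of functions is suitable, then the
orders of vanishing along the components, weighted by some fixed nonnegative
numbers, have nonpositive total mean on every space of functions. On a toric
variety this says that a positive combination of rays is zero. Steinitz's
theorem then selects at most $2n$ of these rays with the same positive span. Our
main step, Theorem \ref{thm_steinitz}, is a version of Steinitz's theorem for
arbitrary varieties.

Several of the tools are borrowed. Proposition \ref{prop_dioph} is a variant, for
incomplete linear systems, of the inequalities of Autissier \cite{autissier} and
Ru--Vojta \cite{RV1}. The choice of a divisor of maximal volume follows the
classical treatment of Minkowski's problem, used for curve classes by Lehmann and
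Xiao \cite{LX}. The selection of components imitates the center of gravity method
of A.~Yu.~Levin and Newman \cite{newman} in convex optimization. For the affine
plane, Xie \cite{xie} has studied when finitely many valuations at infinity leave
a nonconstant polynomial without a pole.

Section \ref{means} describes mean orders of vanishing in terms of convex bodies.
Section \ref{polar} proves the Steinitz theorem and the three results above.
Section \ref{apps} treats integer-valued functions, points of bounded degree, and
the relation to the Nevanlinna constant. Section \ref{falt} returns to Faltings'
irreducible divisors, the main example of \cite{RV2}, in any dimension.

\section{Mean orders of vanishing and their convex bodies}\label{means}

In this section the ground field $F$ is algebraically closed of characteristic
zero. Let $X$ be smooth and projective of dimension $n$, let
$D=E_1+\dots+E_r$ have simple normal crossings, and write $\ord_i$ for the order
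along $E_i$.

\subsection{Functions with restricted poles}

For $I\subseteq[r]=\{1,\dots,r\}$, let $R_I$ be the ring of rational functions on
$X$ with poles only along the $E_i$, $i\in I$. Let $\kappa(I)$ be its
transcendence degree over $F$. This is the Iitaka dimension of
$\sum_{i\in I}E_i$.

Call $I$ \textbf{reduced} if every $E_i$ with $i\in I$ is a pole of some element
of $R_I$. Discarding the other indices makes any $I$ reduced without changing
$R_I$. A reduced $I$ is empty if and only if $R_I=F$.

Let $w$ be a real valuation, trivial on $F$, and let $V\ne0$ be a
finite-dimensional space of functions. A basis of $V$ is \textbf{adapted} to $w$
if it contains a basis of each subspace $\{f\in V: w(f)\ge c\}$. The
\textbf{mean} of $w$ on $V$ is the average of $w$ over an adapted basis.
Equivalently, it is the largest average of $w$ over any basis. We write
$\mu_i(V)$ for the mean of $\ord_i$.

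\subsection{Two inequalities for convex bodies}

If $\ell$ is a nonzero linear form and $\Delta\subseteq\RR^\kappa$ is a convex
body, we write $\ell^-$, $\ell^+$, and $\bar\ell$ for the minimum, maximum, and
average of $\ell$ on $\Delta$.

\begin{lemma}\label{lem_convex}
With this notation:
\begin{enumerate}
\item[(a)] $\ell^+-\ell^-\le(\kappa+1)(\bar\ell-\ell^-)$.
\item[(b)] For $0<\delta<1$, the part of $\Delta$ on which
$\ell\le(1-\delta)\bar\ell+\delta\ell^-$ has volume at least
$e^{-1}(1-\delta)^\kappa\vol\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le u\le1$, shrink $\Delta$ by the factor $1-u$ toward a point where
$\ell=\ell^+$. This shows that $\ell-\ell^-\ge u(\ell^+-\ell^-)$ on a proportion
at least $(1-u)^\kappa$ of $\Delta$. Integrating in $u$ gives (a).

By Gr\"unbaum's theorem \cite{grunbaum}, the part of $\Delta$ on which
$\ell\le\bar\ell$ has volume at least $e^{-1}\vol\Delta$. Shrinking it by the
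factor $1-\delta$ toward a point where $\ell=\ell^-$ gives (b).
\end{proof}

\subsection{Okounkov bodies}

Fix a nonempty reduced set $I$, and let $\kappa=\kappa(I)\ge1$. For
$a\in\RR_{>0}^I$ and $m\in\ZZ_{>0}$ put
$$V_m(a)=\{f\in R_I:\ord_if\ge-ma_i\text{ for all }i\in I\}\;.$$

\begin{lemma}\label{lem_okounkov}
The limit $v(a)=\lim_m m^{-\kappa}\dim V_m(a)$ exists, and is positive and
finite. The function $v$ is nondecreasing in each variable and homogeneous of
degree $\kappa$. For each $i\in I$ there are a convex body
$\Delta_i(a)\subseteq\RR^\kappa$ of volume $v(a)$ and a nonzero linear form
$\ell_i$ with the following properties.
\begin{enumerate}
\item[(a)] Every nonzero $f\in V_m(a)$ satisfies
$-a_i\le\ell_i^-\le m^{-1}\ord_if\le\ell_i^+$.
\item[(b)] $\bar\ell_i=\lim_m m^{-1}\mu_i(V_m(a))$.
\item[(c)] If $a'$ is obtained from $a$ by lowering $a_i$ to a number $b>0$, then
$v(a')$ is the volume of $\Delta_i(a)\cap\{\ell_i\ge-b\}$.
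\end{enumerate}
\end{lemma}

\begin{proof}
This is the construction of \cite{KK,LM}. Let $K$ be the fraction field of $R_I$.
Since $I$ is reduced, $\ord_i(K^*)=e_i\ZZ$ with $e_i>0$. The residue field of
$\ord_i$ on $K$ is a subfield of $F(E_i)$, so it is finitely generated. Its
transcendence degree is $\kappa-1$, by Abhyankar's inequality for the extensions
$K/F$ and $F(X)/K$.

Compose $\ord_i/e_i$ with a flag valuation on a smooth model of this residue
field. We obtain a surjective valuation $\nu\colon K^*\to\ZZ^\kappa$, for the
lexicographic order, with residue field $F$. It satisfies
$\ord_i=\ell_i\circ\nu$, where $\ell_i$ is $e_i$ times the first coordinate.

The set $\Gamma_m=\nu(V_m(a)\setminus\{0\})$ has $\dim V_m(a)$ elements. More
precisely, the subspace of $V_m(a)$ on which $\ord_i\ge c$ has dimension
$\#\{\gamma\in\Gamma_m:\ell_i(\gamma)\ge c\}$. The semigroup
$\bigcup_m\{m\}\times\Gamma_m$ generates $\ZZ^{1+\kappa}$, because $1\in V_1(a)$
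and $\bigcup_mV_m(a)=R_I$. So the closed convex hull $\Delta_i(a)$ of
$\bigcup_m m^{-1}\Gamma_m$ has nonempty interior.

By the approximation theorem \cite[Thm.~1.6]{KK}, the sets $m^{-1}\Gamma_m$ and
$m^{-1}\ZZ^\kappa$ agree on any given compact subset of this interior once $m$ is
large. We also have $\dim V_m(a)=O(m^\kappa)$ by \cite[Cor.~2.1.38]{PAG}. Hence
$\Delta_i(a)$ has finite volume, and so is compact. Moreover, $m^{-\kappa}$ times
the counting measure on $m^{-1}\Gamma_m$ converges weakly to Lebesgue measure on
$\Delta_i(a)$. This gives the existence of $v(a)$ and properties (a)--(c).
Monotonicity is clear. Homogeneity follows from
$V_{\lfloor cm\rfloor}(a)\subseteq V_m(ca)\subseteq V_{\lceil cm\rceil}(a)$.
\end{proof}

The bodies $\Delta_i(a)$ for different $i$ need have nothing in common except
their volume. We shall never compare them in any other way.

\section{The polar number $\pol(X,D)$}\label{polar}

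We keep the notation of Section \ref{means}, with $F=\overline k$ or $F=\CC$, and
put $U=X\setminus D$. In the arithmetic case we enlarge $k$ so that all $E_i$ are
defined over it.

\subsection{A diophantine inequality}

Normalize the absolute values so that the absolute logarithmic height on
projective space is $h(y)=\sum_v\log\|y\|_v$, where $\|y\|_v=\max_j\|y_j\|_v$.
Fix Weil functions $\lambda_{E_i}$, and let
$m_S(x,E_i)=\sum_{v\in S}\lambda_{E_i,v}(x)$.

We use the Subspace Theorem in Vojta's form \cite{vojta_ref}. Let $\mathscr B$ be
a finite set of bases of the space of linear forms in $N$ variables over
$\overline k$. Then there is a finite union of hyperplanes in $\PP^{N-1}$,
depending only on $\mathscr B$, outside of which
\begin{equation}\label{eq_sst}
  \sum_{v\in S}\max_{\mathcal B\in\mathscr B}\sum_{L\in\mathcal B}
  \log\frac{\|y\|_v}{\|L(y)\|_v}\le(N+\eta)h(y)+O(1)
\end{equation}
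for $y\in\PP^{N-1}(k')$. Here $k'$ is any number field over which the forms are
defined, $S$ is any finite set of its places, and $\eta>0$. The implied constant
does not depend on $y$.

Cartan's theorem, in the form given in \cite{vojta_cartan}, is the same
inequality for a linearly nondegenerate entire curve. The sum over $S$ becomes
the average over a circle, $h$ becomes the characteristic function, and a set of
radii of finite measure is excluded.

\begin{proposition}\label{prop_dioph}
Let $I\subseteq[r]$, let $V\ne0$ be a finite-dimensional subspace of $R_I$, and
let $\epsilon>0$. There are a finite extension $k_0/k$ and a proper closed subset
$Z\subseteq X$ with the following property. For every finite extension $k'/k_0$
and every $S$-integral set $\Sigma\subseteq U(k')$,
\begin{equation}\label{eq_dioph}
  \sum_{i\in I}(\mu_i(V)-\epsilon)\,m_S(x,E_i)\le O(1)
  \qquad(x\in\Sigma\setminus Z)\;.
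\end{equation}
Over $\CC$, the same inequality holds for the proximity functions of a
Zariski-dense entire curve in $U$, outside a set of radii of finite measure.
\end{proposition}

\begin{proof}
Let $N=\dim V$. Fix $p\in X(F)$ and let $\sigma=\{i\in I:p\in E_i\}$. Choose
local equations $z_i$ for the $E_i$, $i\in\sigma$, and extend them to a regular
system of parameters at $p$. A nonzero $f\in V$ has an expansion
$\sum_{u\in\ZZ^\sigma}c_uz^u$, in which the exponents are bounded below and the
$c_u$ are power series in the remaining parameters.

Let $M(f)$ be the set of minimal elements of $\{u:c_u\ne0\}$ for the
coordinatewise order. It is finite. Since completion is faithfully flat, we can
write
\begin{equation}\label{eq_local}
  f=\sum_{u\in M(f)}g_uz^u\;,\qquad g_u\in\mathscr O_{X,p}\;.
\end{equation}

For $t\in\RR_{\ge0}^\sigma$ consider the monomial valuation
$w_t(f)=\min_{u\in M(f)}t\cdot u$. We have $w_{t+t'}\ge w_t+w_{t'}$. Also, any
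two filtrations of $V$ have a common adapted basis
\cite[Lemma~3.2]{cz_surfaces}. So the mean of $w_t$ on $V$ is superadditive in
$t$. It is homogeneous too, and the $i$th unit vector gives $\ord_i$. Therefore
this mean is at least $\sum_{i\in\sigma}t_i\mu_i(V)$.

Each $w_t(f)$ is continuous in $t$. By compactness of the simplex
$\sum t_i=1$, there is a finite set of bases of $V$ such that, for every $t$, one
of them satisfies
\begin{equation}\label{eq_basis}
  \sum_{f\in\mathcal B}w_t(f)\ge
  N\sum_{i\in\sigma}\Bigl(\mu_i(V)-\frac\epsilon2\Bigr)t_i\;.
\end{equation}
(If $\sigma$ is empty, any one basis will do.)

Choose a Zariski neighborhood of $p$ on which the functions $g_u$ arising from
these bases are regular, on which $z_i$ is an equation for $E_i$ when
$i\in\sigma$, and which misses $E_i$ when $i\in I\setminus\sigma$. Finitely many
such neighborhoods cover $X$. Let $\mathscr B$ be the resulting finite set of
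bases, and let $k_0$ be a field of definition for all these data.

Let $v\in S$. The compact space $X(k'_v)$ is a finite union of compact sets, each
contained in one of the neighborhoods. On such a set the $z_i$ and $g_u$ are
bounded, so $t_i=\max\{0,-\log\|z_i(x)\|_v\}$ differs by $O(1)$ from both
$-\log\|z_i(x)\|_v$ and $\lambda_{E_i,v}(x)$. By (\ref{eq_local}) we have
$-\log\|f(x)\|_v\ge w_t(f)-O(1)$. Thus (\ref{eq_basis}) gives
\begin{equation}\label{eq_lower}
  \max_{\mathcal B\in\mathscr B}\sum_{f\in\mathcal B}-\log\|f(x)\|_v
  \ge N\sum_{i\in I}\Bigl(\mu_i(V)-\frac\epsilon2\Bigr)\lambda_{E_i,v}(x)-O(1)\;.
\end{equation}

Let $y$ be the vector of values at $x$ of one fixed basis in $\mathscr B$. Let
$b\ge1$ bound the orders of the poles of the elements of $V$. The coordinates of
$y$ have bounded denominators outside $S$ as $x$ runs over $\Sigma$, so
$$h(y)\le\sum_{v\in S}\log\|y\|_v+O(1)\le b\sum_{i\in I}m_S(x,E_i)+O(1)\;.$$
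Now take $\eta=\epsilon/(2b)$ in (\ref{eq_sst}). It follows that the sum over
$v\in S$ of the left side of (\ref{eq_lower}) is at most
$(\epsilon/2)\sum_{i\in I}m_S(x,E_i)+O(1)$. This holds away from the zeros of
finitely many nonzero elements of $V$, which do not depend on $k'$ or $S$. This
proves (\ref{eq_dioph}).

Over $\CC$ the coordinates of $y$ are entire functions, so the characteristic
function of $y$ is at most the circle average of $\log\|y\|$ plus $O(1)$. The
rest of the proof is unchanged.
\end{proof}

\subsection{A Steinitz theorem for orders of vanishing}

The following theorem is purely geometric, and holds over any algebraically
closed field of characteristic zero.

\begin{theorem}\label{thm_steinitz}
Let $I$ be nonempty and reduced. Let $\alpha\in\RR_{\ge0}^I$ be a nonzero vector
such that
\begin{equation}\label{eq_alpha}
  \sum_{i\in I}\alpha_i\mu_i(V)\le0
\end{equation}
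for all finite-dimensional subspaces $V\ne0$ of $R_I$. Put
$J=\{i\in I:\alpha_i=0\}$, $\kappa=\kappa(I)$, and $\kappa'=\kappa(J)$. Then
$\kappa'<\kappa$, and there is a set $T\subseteq I\setminus J$ with
$$R_{I\setminus T}=R_J\qquad\text{and}\qquad
  |T|\le8(\kappa-\kappa')\log(3\kappa)\;.$$
\end{theorem}

We first fix some notation for the proof. By (\ref{eq_alpha}) and Lemma
\ref{lem_okounkov}(b), for every $a\in\RR_{>0}^I$ the averages of the forms
$\ell_i$ on the bodies $\Delta_i(a)$ satisfy
\begin{equation}\label{eq_means}
  \sum_{i\in I}\alpha_i\bar\ell_i\le0\;.
\end{equation}

For each $T\subseteq I\setminus J$ we have $R_J\subseteq R_{I\setminus T}$.
Whenever the inclusion is strict, choose
$f_T\in R_{I\setminus T}\setminus R_J$. Let $\mathscr F$ be the finite set of
functions so chosen. It contains $f_\emptyset$, since $I$ is reduced and
$J\ne I$. For $f\in\mathscr F$ and $i\in I$ put
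$$d(f)=\sum_{j\in I}\alpha_j\max\{0,-\ord_jf\}\;,\qquad
  p_i^f=\frac{\max\{0,-\ord_if\}}{d(f)}\;,\qquad
  q_i=\max_{f\in\mathscr F}p_i^f\;.$$
Here $d(f)>0$ because $f\notin R_J$, and $\alpha\cdot p^f=1$.

Nothing is known about the size of $\mathscr F$. Nevertheless, for a well-chosen
$a$, allowing all of these normalized poles at once has a bounded effect on the
volume.

\begin{lemma}\label{lem_outer}
Let $\theta=0.99$ and $C=25\kappa^3$. There is an $a\in\RR_{>0}^I$ with
$\alpha\cdot a\le1$ and
$$v(a+8\kappa q)\le\theta^{-3}C^{\kappa-\kappa'}v(a)\;.$$
\end{lemma}

\begin{proof}
For $y\ge1$ let
$$A(y)=\{a\in\RR_{>0}^I:\alpha\cdot a\le1\text{ and }a_j\le y\text{ for }j\in J\}
  \;,\qquad\Phi(y)=\sup_{a\in A(y)}v(a)\;.$$
The set $A(y)$ is bounded, so $0<\Phi(y)<\infty$.

We claim that $\Phi(y)\ge cy^{\kappa'}$ for some $c>0$. Choose algebraically
independent $g_1,\dots,g_\kappa\in R_I$, the first $\kappa'$ of which lie in
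$R_J$. Take $a_j=y$ for $j\in J$, and take the other coordinates equal to a
constant so small that $a\in A(y)$. For a small $c_1>0$, independent of $y$ and
$m$, the space $V_m(a)$ contains every monomial in the $g_l$ whose first
$\kappa'$ exponents are at most $c_1my$ and whose other exponents are at most
$c_1m$. The claim follows.

Consequently there are arbitrarily large $y$ with
\begin{equation}\label{eq_growth}
  \Phi(Cy)\ge\theta C^{\kappa'}\Phi(y)\;.
\end{equation}
Otherwise $\Phi(y)/y^{\kappa'}$ would tend to zero along a geometric progression.
Let $\lambda=\theta^{-1/\kappa}>1$. Fix $y$ satisfying (\ref{eq_growth}), so
large that $q_j\le Cy$ and $8\kappa q_j\le(\lambda-1)Cy$ for all $j\in J$. Then
choose $a\in A(Cy)$ with
\begin{equation}\label{eq_max}
  v(a)\ge\theta\,\Phi(Cy)\;.
\end{equation}

We next bound $\alpha\cdot q$. Let $t=2/(3\kappa)$ and $f\in\mathscr F$. The
vector $(a+tp^f)/(1+t)$ lies in $A(Cy)$, so
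$$v(a+tp^f)\le(1+t)^\kappa\Phi(Cy)\le\theta^{-1}e^{2/3}v(a)<2v(a)\;.$$
Put $N=\lfloor mt/d(f)\rfloor$. Both $V_m(a)$ and $f^NV_m(a)$ are subspaces of
$V_m(a+tp^f)$. For large $m$ they therefore meet nontrivially, so there is a
$g\ne0$ such that $g$ and $gf^N$ both lie in $V_m(a)$. Lemma
\ref{lem_okounkov}(a) gives $N|\ord_if|\le m(\ell_i^+-\ell_i^-)$, the extrema
being taken on $\Delta_i(a)$. Letting $m\to\infty$ and using Lemma
\ref{lem_convex}(a), we obtain
$$tp_i^f\le\ell_i^+-\ell_i^-\le(\kappa+1)(\bar\ell_i+a_i)\;.$$
The right side does not depend on $f$, so it bounds $tq_i$. Multiply by
$\alpha_i$ and sum over $i$. By (\ref{eq_means}),
$$\alpha\cdot q\le\frac{\kappa+1}{t}\le3\kappa^2\;.$$

Thus $\alpha\cdot(a+8\kappa q)\le1+24\kappa^3\le C$. The coordinates of
$a+8\kappa q$ indexed by $J$ are at most $\lambda Cy$. Hence
$(a+8\kappa q)/(\lambda C)\in A(y)$. By (\ref{eq_growth}) and (\ref{eq_max}),
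\[
  v(a+8\kappa q)\le\theta^{-1}C^\kappa\Phi(y)
  \le\theta^{-3}C^{\kappa-\kappa'}v(a)\;.\qedhere
\]
\end{proof}

Fix such a vector $a$. For $T\subseteq I\setminus J$ define $a^T$ by
$$a^T_i=\begin{cases}a_i&\text{if }i\in T,\\
  a_i+8\kappa q_i&\text{if }i\notin T.\end{cases}$$

\begin{lemma}\label{lem_cut}
If $T\subseteq I\setminus J$ and $R_{I\setminus T}\ne R_J$, then there is an
$i\in I\setminus(J\cup T)$ such that
$$v\bigl(a^{T\cup\{i\}}\bigr)\le\Bigl(1-\frac7{8e}\Bigr)v(a^T)\;.$$
\end{lemma}

\begin{proof}
In this proof, minima and averages are taken on the bodies $\Delta_i(a^T)$. Let
$f=f_T$. Since $p_i^f=0$ for $i\in T$, the space $V_m(a^T)$ contains $f^N$ for
$N=\lfloor8\kappa m/d(f)\rfloor$. It also contains $1$. By Lemma
\ref{lem_okounkov}(a), $\ell_i^-\le-8\kappa p_i^f$ for every $i$. Therefore
$$\sum_{i\in I}\alpha_i\ell_i^-\le-8\kappa\;.$$
Let $\delta=1/(8\kappa)$. Together with (\ref{eq_means}) and
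$\alpha\cdot a\le1$, this gives
$$\sum_{i\in I}\alpha_i\bigl((1-\delta)\bar\ell_i+\delta\ell_i^-+a_i\bigr)\le0\;.$$
So there is an $i\notin J$ with $(1-\delta)\bar\ell_i+\delta\ell_i^-\le-a_i$.

By Lemma \ref{lem_convex}(b), we have $\ell_i<-a_i$ on a proportion at least
$e^{-1}(1-\delta)^\kappa\ge7/(8e)$ of $\Delta_i(a^T)$. In particular $i\notin T$,
because $\ell_i\ge-a_i^T$ on this body. Lemma \ref{lem_okounkov}(c) now gives the
result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_steinitz}]
Start with $T=\emptyset$ and apply Lemma \ref{lem_cut} until
$R_{I\setminus T}=R_J$. At least one step is taken, since $R_I\ne R_J$. We have
$1-7/(8e)<e^{-0.388}$ and $a^T\ge a$. So Lemma \ref{lem_outer} gives
$$v(a)\le v(a^T)\le e^{-0.388|T|}\,\theta^{-3}C^{\kappa-\kappa'}v(a)\;.$$
As $|T|\ge1$ and $\theta^{-3}<1.04<e^{0.388}$, this forces $\kappa'<\kappa$.
Since $\theta^{-3}C\le(3\kappa)^3$, we then get
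$0.388\,|T|\le3(\kappa-\kappa')\log(3\kappa)$, which implies the stated bound.
\end{proof}

\subsection{Proof of the Main Theorem}

Call a nonempty reduced set $I$ \textbf{positive} if some convex combination of
vectors $(\mu_i(V))_{i\in I}$, for finite-dimensional $0\ne V\subseteq R_I$, has
all its coordinates positive. If $I$ is not positive, then a hyperplane separates
the convex hull of these vectors from the open positive orthant. This yields a
nonzero $\alpha\in\RR_{\ge0}^I$ satisfying (\ref{eq_alpha}).

\begin{proof}[Proof of the Main Theorem]
We first show that a positive set exists. Suppose not. Let $I_0$ be the reduced
set obtained from $[r]$. Given a nonempty reduced $I_l$, apply Theorem
\ref{thm_steinitz} to it, and let $I_{l+1}$ be the reduced set obtained from $J$.
We have $\kappa(I_{l+1})<\kappa(I_l)$, and we get a set $T_l$ with
$$R_{I_l\setminus T_l}=R_{I_{l+1}}\;,\qquad
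  |T_l|\le8\bigl(\kappa(I_l)-\kappa(I_{l+1})\bigr)\log(3n)\;.$$
The process ends with the empty set, and $T=\bigcup_lT_l$ has at most $s(n)$
elements. A regular function on $U$ with no pole along any $E_i$, $i\in T$, lies
in every $R_{I_l}$ by induction, and so is constant. Hence $\pol(X,D)\le s(n)$,
contrary to hypothesis.

Now let $I$ be positive, and let $\Sigma\subseteq U(k')$ be $S$-integral. Apply
Proposition \ref{prop_dioph} to each of the finitely many spaces in the convex
combination, with $\epsilon$ smaller than every coordinate of that combination.
We may enlarge $k'$ to contain the fields $k_0$ that occur. Proximity functions
of effective divisors are bounded below, so combining the inequalities gives
$$\sum_{i\in I}m_S(x,E_i)\le O(1)\qquad(x\in\Sigma\setminus Z_0)\;.$$
Here $Z_0$ is a proper closed subset independent of $k'$, $S$, and $\Sigma$.

Let $f\in R_I$, and enlarge $k'$ so that $f$ is defined over it. By integrality,
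$h(f(x))$ is at most a constant times the sum above, plus $O(1)$. By Northcott's
theorem,
\begin{equation}\label{eq_finite}
  \text{each $f\in R_I$ takes finitely many values on $\Sigma\setminus Z_0$.}
\end{equation}
Since $R_I\ne F$, the set $\Sigma$ is not Zariski dense.

If $\phi\colon\CC\to U$ had Zariski-dense image, the same argument would bound
the characteristic function of $f\circ\phi$ along a sequence of radii tending to
infinity. Then $f\circ\phi$ would be constant for all $f\in R_I$, which is
impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_runge}]
Take a resolution $\pi\colon X'\to X$ such that the complement $D$ of
$\pi^{-1}(U)$ is a simple normal crossings divisor. Given at most $s(n)$
components of $D$, choose a point in the image of each. The function provided by
the hypothesis pulls back to a nonconstant regular function on $X'\setminus D$
with no pole along those components. So $\pol(X',D)>s(n)$, and $X'\setminus D$ is
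degenerate.

The map $\pi^{-1}(U)\to U$ is proper and birational. Hence Zariski-dense entire
curves lift to $\pi^{-1}(U)$. So do integral points in the locus where $\pi$ is
an isomorphism, after $S$ is enlarged. Thus $U$ is degenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_big}]
Let $I$ be the reduced set obtained from $[r]$. If $I$ were not positive, Theorem
\ref{thm_steinitz} would give a set $T$ with $|T|\le s(n)$ and
$\kappa([r]\setminus T)=\kappa(I\setminus T)<n$, contrary to hypothesis. So
(\ref{eq_finite}) holds for this $I$. Choose algebraically independent
$f_1,\dots,f_n\in R_I$. Let $Z$ be a proper closed subset that contains $Z_0$ and
outside of which $(f_1,\dots,f_n)\colon U\to\mathbb A^n$ is quasi-finite. Then
$Z$ has the required property.
\end{proof}

\section{Some applications}\label{apps}

\noindent{\bf Application 1}. One form of Siegel's theorem says that a function
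on a curve that takes $S$-integer values at infinitely many rational points has
at most two poles. In any dimension we have the following.

\begin{theorem}\label{thm_values}
Let $X$ be a projective variety of dimension $n\ge1$ over $k$. Suppose that
$\phi_1,\dots,\phi_q\in k(X)$ take values in $\mathscr O_{k,S}$ on a common
Zariski-dense subset of $X(k)$. Then there is a set of at most $s(n)$ points of
$X(\overline k)$ such that every nonconstant element of
$\overline k[\phi_1,\dots,\phi_q]$ fails to be regular at one of them.
\end{theorem}

\begin{proof}
Let $X'\subseteq X\times(\PP^1)^q$ be the closure of the graph of
$(\phi_1,\dots,\phi_q)$, and let $U=X'\cap(X\times\mathbb A^q)$. The given points
lift to a dense $S$-integral subset of $U$. By Corollary \ref{cor_runge}, there
is a set of at most $s(n)$ points of $X'$ such that no nonconstant regular
function on $U$ is regular at all of them. Take their images in $X$.
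\end{proof}

For divisors, the same corollary replaces the ratio $q/m$ of Theorem B by the
least number of points needed to meet all the $D_j$. The latter number is always
at least $q/m$.

\begin{theorem}\label{thm_pierce}
Let $D_1,\dots,D_q$ be effective Cartier divisors on a projective variety $X$ of
dimension $n\ge1$, each having a multiple with two linearly independent sections.
Suppose that no set of at most $s(n)$ geometric points meets all of them. Then
$U=X\setminus\bigcup\Supp D_j$ is degenerate. If moreover the $D_j$ are ample,
then all $S$-integral subsets of $U$ are finite, and all entire curves in $U$ are
constant.
\end{theorem}

\begin{proof}
Any set of at most $s(n)$ points misses some $D_j$, and there is a nonconstant
function regular off $D_j$. So Corollary \ref{cor_runge} applies. In the ample
case the hypotheses pass to every positive-dimensional closed subvariety that
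meets $U$. Apply the first assertion to the components of the Zariski closure of
the integral set or of the curve.
\end{proof}

\noindent{\bf Application 2}. Since the bound depends only on the dimension, it
can be applied to subvarieties of symmetric powers about which nothing else is
known. A set of algebraic points of $U$ is called $S$-integral if it consists of
points of one model with values in the integral closure of $\mathscr O_{k,S}$ in
$\overline k$.

\begin{theorem}\label{thm_degree}
Let $U$ be a nonempty open subset of a projective variety $X$ of dimension
$n\ge1$ over $k$, and let $\delta\in\ZZ_{>0}$. Suppose that for every set of at
most $\delta\,s(\delta n)$ points of $X(\overline k)$, some nonconstant rational
function is regular on $U$ and at those points. Then no $S$-integral set of
points of $U$ of degree at most $\delta$ over $k$ is Zariski dense.
\end{theorem}

\begin{proof}
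Suppose that such a set $\Sigma$ is dense. We may assume that its points all have
the same degree $d\le\delta$. Their Galois orbits give an $S$-integral set of
rational points on $\Sym^dU$. Shrinking $\Sigma$ while keeping it dense, we may
assume that the closure $Y$ of this set in $\Sym^dX$ is irreducible. Then $Y$ is
geometrically integral, since its rational points are dense, and
$1\le\dim Y\le\delta n$.

A set of at most $s(\dim Y)$ points of $Y$ involves at most $\delta\,s(\delta n)$
points of $X$. Let $f$ be nonconstant and regular on $U$ and at these points. The
elementary symmetric functions of $f(x_1),\dots,f(x_d)$ are regular on
$Y\cap\Sym^dU$ and at the chosen points of $Y$. They are not all constant on $Y$,
since $f$ takes infinitely many values on $\Sigma$. By Corollary \ref{cor_runge},
$Y\cap\Sym^dU$ is degenerate, which is a contradiction.
\end{proof}

\noindent{\bf Application 3}. A condition of our type is also necessary for the
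criterion $\Nevbir<1$ of \cite{RV1,RV2}.

\begin{proposition}\label{prop_converse}
Let $X$ and $D$ be as in Definition \ref{def_pol}, and let $L$ be an effective
divisor with support $D$. If $\Nevbir(L)<1$, then $\pol(X,D)>1$.
\end{proposition}

\begin{proof}
By the definition of $\Nevbir$ \cite[Def.~1.1]{RV2}, there are an integer $N>0$,
a subspace $V\subseteq H^0(X,\mathscr O(NL))$, and a number $\mu>\dim V>1$ with
the following property. Near each point of some proper birational model of $X$,
the sum of the divisors of the elements of some basis of $V$ is at least the
pull-back of $\mu NL$. In particular $D\ne0$.

Let $E$ be a component of $D$, and take such a basis over a general point of $E$.
Regard its elements as regular functions on $X\setminus D$. Their product has
order at least $(\mu-\dim V)N\ord_EL>0$ along $E$. So it is nonconstant and has
no pole along $E$.
\end{proof}

\begin{remark}
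Ru and Vojta ask in \cite[\S\,5]{RV2} whether some variant of their method could
give finiteness of integral points on the moduli spaces $\mathcal A_{g,N}$. The
Main Theorem does not do this for $g\ge2$. Every finite \'etale cover of
$\mathcal A_{g,N}$ has a normal compactification with boundary of codimension
$g$, so its polar number is $0$. By Proposition \ref{prop_converse}, no divisor
$L$ supported on the whole boundary of a normal crossings compactification of
such a cover has $\Nevbir(L)<1$ either.
\end{remark}

\section{The examples of Faltings in any dimension}\label{falt}

Faltings \cite{faltings} proved finiteness of integral points on the complements
of the branch curves of certain generic projections of surfaces to $\PP^2$. His
theorem was extended by Zannier \cite{zannier} and Levin
\cite[\S\,13]{levin_annals}, and reproved in \cite[\S\,5]{RV2}. Other irreducible
divisors with this property, in every dimension at least two, are constructed in
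\cite{CGMP}.

The proof in \cite{RV2} relies on a precise description of the Galois closure and
on the ampleness of certain divisors on it. With Corollary \ref{cor_runge}, a
count of ramified sheets is enough.

\begin{theorem}\label{thm_cover}
Let $\pi\colon X\to B$ be a finite surjective morphism of degree $d$ between
smooth projective varieties of dimension $n\ge1$, with ample ramification divisor
$R$. Suppose that every geometric fiber of $\pi$ has at least $d-c$ points
outside $R$, where
$$d>c\,s(n)\;.$$
Then all $S$-integral subsets of $B\setminus\pi(R)$ are finite, and all entire
curves in $B\setminus\pi(R)$ are constant.
\end{theorem}

\begin{proof}
Let $\widetilde U\subseteq X^d$ consist of the orderings of the fibers over
$B\setminus\pi(R)$. It is a finite \'etale cover of $B\setminus\pi(R)$. A
nonconstant entire curve lifts to $\widetilde U$. By the Chevalley--Weil theorem,
so does an infinite integral set, after $k$ and $S$ are enlarged. In either case,
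let $Y$ be a positive-dimensional component of the Zariski closure of the lift in
$X^d$. Then $Y\cap\widetilde U$ is open in $Y$ and is not degenerate. The
projections $x_j\colon Y\to X$ are finite, because $Y$ is finite over $B$.

Let $y$ be a geometric point of $Y$, with image $b\in B$. In the complex
topology, $y$ is a limit of points of $\widetilde U$, and $\pi$ is a local
isomorphism off $R$. Hence every point of $\pi^{-1}(b)\setminus R$ occurs among
the coordinates of $y$. So at most $c$ coordinates of $y$ lie on $R$.

Given at most $s(n)$ points of $Y$, there is therefore an index $j$ such that
$x_j$ maps all of them, as well as $Y\cap\widetilde U$, into the affine variety
$X\setminus R$. Pull back a regular function on $X\setminus R$ that is
nonconstant on $x_j(Y)\setminus R$. This verifies the hypothesis of Corollary
\ref{cor_runge} for $Y\cap\widetilde U$, a contradiction.
\end{proof}

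When $B=\PP^n$ and $d>1$, the divisor $R$ is automatically ample \cite{ein}. For
Faltings' projections, four sheets ramify over a node of the branch curve and
three over a cusp, so $c=4$. Since $s(2)=28$, Theorem \ref{thm_cover} applies to
all of them of degree at least $113$, without the ampleness condition on the
Galois closure used in \cite[\S\,5]{RV2}. It does not recover the cases of
smaller degree.

\end{document}
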